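\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\hH}{\widehat{\mathcal H}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\fG}{\mathfrak G}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Duality for elliptic spin Calogero--Moser systems]{Fourier--Mukai duality for elliptic Cherednik algebras and spin Calogero--Moser systems}
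\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the sheaf of Cherednik algebras of a finite group acting on an abelian variety is derived equivalent to a classical Cherednik algebra on the dual abelian variety. As a consequence, we determine all quantum integrals of the elliptic spin Calogero--Moser operator, for every root system, every irreducible spin representation and all couplings. They form an algebra isomorphic to the commutant of the Gaudin Hamiltonians. In type $A$ this is a polynomial algebra, and the orders of its generators are the hook lengths of a Young diagram.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The spin Calogero--Moser model describes particles which exchange internal degrees of freedom through an inverse square potential \cite{HH,MP}. Its rational and trigonometric versions exist for every root system and every representation $U$ of the Weyl group $W$ \cite{Ch94}, and they are controlled by commuting Dunkl operators. As a result, every $W$-equivariant polynomial in the momenta with values in $\End U$ is the symbol of a quantum integral. In type $A$ this gives the Yangian symmetry of Bernard, Gaudin, Haldane, and Pasquier \cite{BGHP}. Feigin, Vasilev, and Vrabec \cite{FVV}, extending the scalar construction of \cite{F}, restricted these systems to parabolic strata. They obtained rational and trigonometric spin systems with non-symmetric singularities and, in type $A$, extra integrals for them.

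The elliptic case is different, because the Cherednik algebra becomes a sheaf \cite{Et} and in general there are no global Dunkl operators. Buchstaber, Felder, and Veselov \cite{BFV}, and then Etingof and Ma \cite{EM}, found commuting Dunkl operators depending on an auxiliary line bundle. They are singular when this bundle is trivial. Integrability for all root systems was proved by Cherednik \cite{Ch95}. Etingof, Felder, Ma, and Veselov \cite{EFMV} obtained the scalar integrals by substituting elliptic Dunkl operators into \emph{classical} Hamiltonians with dual couplings, which cancels the singularity. Chalykh developed this method in \cite{Ch19} and applied it to the spin system and the Inozemtsev chain in \cite{Ch24}. Earlier, Dittrich and Inozemtsev \cite{DI} had found the first spin integrals by a direct computation and raised the problem of constructing the whole ring of them.

Another line of work looks for a spectral decomposition of the whole category of modules, in the spirit of the geometric Langlands correspondence. Laumon \cite{La} and Rothstein \cite{Ro} identified the derived category of $\cD$-modules on an abelian variety $X$ with that of sheaves on the moduli space $X^\natural$ of line bundles with connection. Polishchuk and Rothstein \cite{PR} extended this to a class of filtered algebras. Arinkin \cite{Ar} proved such a correspondence for the Painlev\'e~VI space, which is related to Calogero--Moser systems of rank one. A duality of couplings for rank one systems was studied by Argyres, Chalykh, and L\"u \cite{ACL}. In higher rank, Groechenig \cite{Gr} treated Hilbert schemes, which correspond to zero coupling. Nevins \cite{Ne} obtained a decomposition for the quantum Calogero--Moser system of type $A$, generically and in positive characteristic.

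In this paper, we establish a global spectral decomposition over $\C$, for every finite group $W$ of automorphisms of $X$ and all couplings $c$. Let $\cH$ be the corresponding sheaf of quantum Cherednik algebras. We construct an equivalence
\[
D^b(\hH)\simeq D^b(\cH),
\]
where $\hH$ is a \emph{classical} Cherednik algebra deforming $\cO_{X^\natural}\rtimes W$. Its couplings are a finite Fourier transform of $c$ (Theorem~\ref{main}). For the symmetric group and $c\ne0$, and for wreath products and generic $c$, the left-hand side is the derived category of coherent sheaves on a smooth variety (Theorem~\ref{variety}). The classical limit is a duality of elliptic Calogero--Moser systems over the whole base of the integrable system (Proposition~\ref{classical}).

Under this equivalence, spin Calogero--Moser systems correspond to Verma modules of a classical \emph{rational} Cherednik algebra. This allows us to find all their integrals (Theorem~\ref{integrals}). For the operator
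\begin{equation}\label{standard}
L_U=\Delta-\sum_{\alpha\in R_+}(\alpha,\alpha)\,c_\alpha(c_\alpha+P_\alpha)\,\wp((\alpha,x))
\end{equation}
with irreducible $U$, a homogeneous equivariant polynomial $a(\xi)\in\End U$ is the symbol of an integral if and only if it commutes with the Gaudin Hamiltonians
\[
\sum_{\alpha\in R_+}c_\alpha(\alpha,\alpha)\frac{(\alpha,\eta)}{(\alpha,\xi)}P_\alpha .
\]
Moreover, the algebra of integrals is isomorphic to the algebra of such symbols. In type $A$ it is a polynomial algebra in each spin sector, and no non-abelian symmetry beyond $gl_r$ remains of the Yangian (Corollary~\ref{hooks}). These integrals also descend to elliptic versions of the restricted systems of \cite{FVV} (Corollary~\ref{restricted}).

The proof combines the Dunkl operators of \cite{EM} with the idea, due to \cite{PR}, of transporting a filtered algebra through the Poincar\'e bundle. The cancellation of poles on which it rests is the one discovered in \cite{EFMV}. The new point is that this cancellation defines an invertible bimodule between two sheaves of Cherednik algebras, at every point of the dual variety. We do not identify the dual varieties with moduli spaces of connections. For the restricted systems, we do not claim to have found all the integrals.

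Section~\ref{review} recalls elliptic Cherednik algebras. In Section~\ref{dual}, we construct the dual algebra and the bimodule. Section~\ref{duality} contains the equivalence and its first consequences. In Section~\ref{spin}, we apply it to spin systems.

\section{Elliptic Cherednik algebras}\label{review}

Let $X=V/\Lambda$ be a complex abelian variety of dimension $n$, and let $W$ be a finite group of automorphisms of $X$ fixing the origin. We fix a $W$-invariant Hermitian form on $V$ and unitary coordinates $x_1,\dots,x_n$. For every reflection $s\in W$, choose a linear form $\alpha_s$ with kernel $V^s$. The connected components $T$ of the fixed locus $X^s$ are called reflection hypertori. Let $c$ be a $W$-invariant complex function on the set of pairs $(s,T)$.

Let $\hbar\in\{0,1\}$. Denote by $\cD$ the sheaf of algebras generated by $\cO_X$ and commuting elements $p_y$, linear in $y\in V$, with $[p_y,f]=\hbar\,\partial_yf$. Put $\cD_{\rm rat}=\C(X)\otimes_{\cO_X}\cD$.

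Let $\Xi\subset X$ be a $W$-stable affine open set. For each $T$, choose a rational $1$-form $\omega_T$ on $\Xi$ whose only singularity is a logarithmic pole along $T$ with residue $1$. The Cherednik algebra $\cH(\Xi)$ is the subalgebra of $\cD_{\rm rat}\rtimes W$ generated by $\cO(\Xi)$, $W$, and the operators
\begin{equation}\label{Dunkl}
p_y+\sum_{(s,T)}c(s,T)\,\omega_T(y)\,s\qquad(y\in V).
\end{equation}
It does not depend on the choice of the forms, and we obtain a sheaf of algebras $\cH$ on $X/W$. This is the sheaf defined in \cite{Et}, with the twist corresponding to the potential gauge (cf.\ \cite{EFMV}). We call it quantum if $\hbar=1$ and classical if $\hbar=0$. We use two standard properties \cite{Et,BE}.

\begin{itemize}
\item[(PBW)] The filtration $F_m\cH$ by order satisfies
\[
\gr\cH=(\cO_X\otimes\Sym V)\r×W .
\]
\item[(Loc)] Let $x\in X$ have stabiliser $W_x$. In linear coordinates centred at $x$, the operators
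\[
p_y+\sum_{(s,T):\,T\ni x}c(s,T)\frac{\alpha_s(y)}{\alpha_s}\,s
\]
are the commuting Dunkl operators of a rational Cherednik algebra of $W_x$. Let $\cH_x$ be generated by them, $W_x$, and the analytic germs at $x$. Then an element of $\cD_{\rm rat}\rtimes W$ lies in $\cH(\Xi)$ if and only if its germ at each $x\in\Xi$ lies in $\cH_x\cdot\C W$. Modules over $\cH_x$ induce modules over $\cH(\Xi)$, and every module supported on the orbit $Wx$ is obtained in this way.
\end{itemize}

Unless stated otherwise, modules are quasi-coherent right modules. We write $D(\cH)$ for their unbounded derived category and $D^b(\cH)$ for the subcategory of bounded complexes with coherent cohomology.

\section{The dual Cherednik algebra}\label{dual}

\subsection{The Poincar\'e bundle}
For a unitary character $\chi$ of $X$, let $\lambda_\chi\in V$ be the vector with coordinates $\partial\log\chi/\partial\bar x_i$. These vectors form a lattice $\Lambda^\vee$, and $Y=V/\Lambda^\vee$ is the dual abelian variety. The local sections of the Poincar\'e bundle $\cP$ on $X\times Y$ are the functions $\sigma(x,\lambda)$, holomorphic in $\lambda$, such that
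\begin{equation}\label{Poincare}
\Big(\frac{\partial}{\partial\bar x_i}+\lambda_i\Big)\sigma=0,\qquad
\sigma(x,\lambda+\lambda_\chi)=\chi(x)^{-1}\sigma(x,\lambda).
\end{equation}
Meromorphic sections on $X\times Y$ are rational, so we may use this model to construct algebraic objects. For $w\in W$, put
\[
(w\sigma)(x,\lambda)=\sigma(w^{-1}x,w^{-1}\lambda),\qquad
(w_X\sigma)(x,\lambda)=\sigma(w^{-1}x,\lambda).
\]
The first formula defines an action of $W$ on $\cP$. The second gives a section of the bundle $w_X\cP=(w\times1)_*\cP$.

Let $\cA$ be the direct image on $Y$ of the sheaf $\cP\otimes\cD\otimes\cP^{-1}$ of operators on $\cP$ along $X$. Locally in $\lambda$, it is the polynomial algebra over $\cO_Y$ generated by the operators $p_y$, which act on \eqref{Poincare} as $\hbar\partial_y$. Thus $\cA$ is commutative and $W$-equivariant, and its part of order at most one is an extension
\begin{equation}\label{ext}
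0\to\cO_Y\to\cA_1\to V\otimes\cO_Y\to0 .
\end{equation}
If $\hbar=1$, then $\Spec_Y\cA=X^\natural$. If $\hbar=0$, then $\Spec_Y\cA=T^*Y$.

\subsection{Dual couplings}
Let $s$ be a reflection, and let $X^s_0$ be the identity component of $X^s$. The quotient $E_s=X/X^s_0=\C/\alpha_s(\Lambda)$ is an elliptic curve with coordinate $z=\alpha_s(x)$. We denote its area by $A_s$. The hypertori $T\subset X^s$ are the fibres over the points $z_T$ of the finite subgroup $\pi_0(X^s)\subset E_s$.

Let $\bar\alpha_s\in V$ be the vector whose coordinates are conjugate to the coefficients of $\alpha_s$. Then
\[
\lambda-s\lambda=m_s(\lambda)\,\bar\alpha_s,\qquad
m_s(\lambda)=\frac{(1-\det s)\,\alpha_s(\lambda)}{|\alpha_s|^2}.
\]
The vector $\lambda_\chi$ is proportional to $\bar\alpha_s$ exactly when $\chi$ is a character of $E_s$. In this case $\lambda_\chi=m_\chi\bar\alpha_s$, where $m_\chi=\partial_{\bar z}\log\chi$. Hence the preimage of $Y^s$ in $V$ is the union of the hyperplanes
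\begin{equation}\label{hyperplane}
m_s(\lambda)=-m_\chi,\qquad \chi\text{ a character of }E_s .
\end{equation}
Translation by $\lambda_{\chi'}$ multiplies $\chi$ by $(\chi'\circ s^{-1})/\chi'$, and these ratios are precisely the characters of $X$ that are trivial on $X^s$. So the components $K$ of $Y^s$ correspond bijectively to the characters $\chi_K$ of the group $\pi_0(X^s)$. We define
\begin{equation}\label{dualc}
c^\vee(s,K)=-\frac{\pi\,|\alpha_s|^2}{(1-\det s)\,A_s}\sum_{T\subset X^s}\chi_K(T)^{-1}\,c(s,T).
\end{equation}
This does not depend on the scaling of $\alpha_s$. The map $c\mapsto c^\vee$ is a linear bijection between the spaces of couplings for $X$ and for $Y$.

Put $\cA_\eta=\cA\otimes_{\cO_Y}\C(Y)$. For a $W$-stable affine open set $\Omega\subset Y$, let $\hH(\Omega)\subset\cA_\eta\rtimes W$ be generated by $\cO(\Omega)$, $W$, and the elements
\begin{equation}\label{dualDunkl}
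P+\sum_{(s,K)}c^\vee(s,K)\,\omega_K(y)\,s,
\end{equation}
where $P\in\cA_1(\Omega)$ has constant symbol $y\in V$. The sequence \eqref{ext} splits $W$-equivariantly over $\Omega$. Therefore $\hH(\Omega)$ is isomorphic to the \emph{classical} Cherednik algebra of $(Y,W,c^\vee)$ on $\Omega$, whatever the value of $\hbar$. In particular, the sheaf $\hH$ has properties (PBW) and (Loc). The constant $\hbar$ only enters through the gluing.

\subsection{The bimodule}
Let $k_s(z,m)$ be the Kronecker function of $E_s$, that is, the unique solution on $E_s$ of $(\partial_{\bar z}+m)k=\pi\delta_0$. If $\alpha_s$ is scaled so that $\alpha_s(\Lambda)=\Z+\tau\Z$, then
\[
k_s(z,m)=e^{m(z-\bar z)}\,\frac{\theta'(0)\,\theta(z+a)}{\theta(z)\,\theta(a)},\qquad a=\frac{A_s m}{\pi},
\]
where $\theta$ is the odd theta function. It has a simple pole at $z=0$ with residue $1$, and a simple pole at $m=0$ with residue $\pi/A_s$. By uniqueness,
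\begin{equation}\label{shift}
k_s(z,m+m_\chi)=\chi(z)^{-1}k_s(z,m).
\end{equation}
Hence its poles in $m$ are the points $-m_\chi$, with residues $\pi\chi(z)/A_s$. Put
\[
\varphi_s(x,\lambda)=\sum_{T\subset X^s}c(s,T)\,k_s\big(\alpha_s(x)-z_T,\,m_s(\lambda)\big).
\]

\begin{lemma}\label{Kronecker}
The function $\varphi_s$ is a rational section of $\cP\otimes(s_X\cP)^{-1}$. Its poles are simple and lie on $X^s\times Y$ and $X\times Y^s$. For any section $\sigma$ of $\cP$ over $\Xi\times\Omega$, we have, modulo regular sections,
\begin{align}
\alpha_s(y)\,\varphi_s\cdot s_X\sigma&\equiv c(s,T)\,\omega_T(y)\,\sigma&&\text{at a generic point of }T\times Y,\label{resX}\\
\alpha_s(y)\,\varphi_s\cdot s_X\sigma&\equiv-c^\vee(s,K)\,\omega_K(y)\,s\sigma&&\text{at a generic point of }X\times K.\label{resY}
\end{align}
\end{lemma}

\begin{proof}
Away from its poles, $\varphi_s$ is killed by $\partial/\partial\bar x_i+(\lambda-s\lambda)_i$. By \eqref{shift}, translation of $\lambda$ by $\lambda_{\chi'}$ multiplies it by $\chi'(s^{-1}x)/\chi'(x)$; here we use that this character equals $1$ at each $z_T$. This proves the first claim, and the second follows from \eqref{hyperplane}. Relation \eqref{resX} holds because $s_X\sigma=\sigma$ on $T\times Y$.

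Represent $K$ by a hyperplane \eqref{hyperplane}. The polar part of $\alpha_s(y)\varphi_s$ along it is
\[
\frac{\pi}{A_s}\,\frac{\alpha_s(y)}{m_s(\lambda)+m_\chi}\,\chi(x)\sum_T\chi(z_T)^{-1}c(s,T)
\equiv-c^\vee(s,K)\,\omega_K(y)\,\chi(x).
\]
On this hyperplane $s\lambda=\lambda+\lambda_\chi$, and so $s^{-1}\lambda=\lambda-\lambda_{\chi\circ s}$. By \eqref{Poincare}, $s\sigma=\chi(x)\,s_X\sigma$ there. This gives \eqref{resY}.
\end{proof}

Consider the right $\cH$-module
\[
\cK(\Xi\times\Omega)=\cP(\Xi\times\Omega)\otimes_{\cO(\Xi)}\cH(\Xi).
\]
The algebra $\cO(\Omega)\rtimes W$ acts on it from the left, with $w(\sigma\otimes h)=w\sigma\otimes wh$. Let $\cK_\eta=\cK\otimes_{\cO_Y}\C(Y)$, and let $\mathcal G$ be the algebra of global $\C(Y)$-linear endomorphisms of the $\cH$-module $\cK_\eta$. It consists of the global sections of $\cP\otimes\cH\otimes\cP^{-1}$ on the abelian variety $X_{\C(Y)}$. Its elements can be written as sums $\sum_w a_w\,w_X$, where $a_w$ is an operator from $w_X\cP$ to $\cP$ with rational coefficients. We call $a_1$ the identity component.

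The commutativity in the next lemma is the theorem of Etingof and Ma \cite{EM}; we include a short proof.

\begin{lemma}\label{commute}
For $P\in\cA_\eta$ of order at most one, with symbol $y\in V\otimes\C(Y)$, put
\[
D(P)=P+\sum_s\alpha_s(y)\,\varphi_s\,s_X .
\]
Then $D$ extends to a $W$-equivariant isomorphism of algebras $\cA_\eta\to\mathcal G$ which preserves symbols.
\end{lemma}

\begin{proof}
By \eqref{resX}, in a local trivialisation of $\cP$ the operator $D(P)$ differs from \eqref{Dunkl} by a regular element of order zero. So $D(P)\in\mathcal G$.

By (PBW), the symbol of an element of $\mathcal G$ is a global section of
\[
\bigoplus_{w\in W}\Sym V\otimes\cP\otimes(w_X\cP)^{-1}.
\]
For $w\neq1$, the line bundle $\cP\otimes(w_X\cP)^{-1}$ on $X_{\C(Y)}$ is algebraically trivial but not trivial, since $W$ acts faithfully on $Y$. It therefore has no non-zero sections. Hence all symbols lie in $\C(Y)\otimes\Sym V$, and \emph{an element of $\mathcal G$ with zero identity component is zero}.

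The identity component of $D(P)D(P')$ is
\[
PP'+\sum_s\alpha_s(y)\,\alpha_{s^{-1}}(y')\,\varphi_s\cdot s_X(\varphi_{s^{-1}}).
\]
It is symmetric in $P$ and $P'$, because $\alpha_{s^{-1}}$ is proportional to $\alpha_s$. So the operators $D(P)$ commute, and $D$ extends to a homomorphism. It is bijective on symbols, hence bijective. Finally, $wD(P)w^{-1}$ and $D(wP)$ lie in $\mathcal G$ and have the same identity component.
\end{proof}

By Lemma~\ref{commute}, the algebra $\cA_\eta\rtimes W$ acts on $\cK_\eta$ from the left, commuting with $\cH$.

\begin{prop}\label{bimodule}
The subalgebra $\hH\subset\cA_\eta\rtimes W$ preserves $\cK$. The map
\begin{equation}\label{free}
\hH\otimes_{\cO_Y}\cP\longrightarrow\cK=\cP\otimes_{\cO_X}\cH,\qquad a\otimes\sigma\mapsto a(\sigma\otimes1),
\end{equation}
is a filtered isomorphism of left $\hH$-modules and of right $\cO_X$-modules.
\end{prop}

\begin{proof}
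Let $a$ be an element \eqref{dualDunkl}. As it commutes with $\cH$, it suffices to show that $a(\sigma\otimes1)\in\cK$. This is a rational section of the vector bundle $\cP\otimes F_1\cH$ on $\Xi\times\Omega$. It can only have poles along the divisors $\Xi\times K$. At a generic point of such a divisor, the only singular terms are
\[
\big(\alpha_s(y)\,\varphi_s\cdot s_X\sigma+c^\vee(s,K)\,\omega_K(y)\,s\sigma\big)\otimes s,
\]
for the reflections $s$ fixing $K$. They are regular by \eqref{resY}. So the section has no poles.

The map \eqref{free} is filtered. By (PBW) for both algebras, its associated graded map is
\begin{equation}\label{grmap}
f\,w\otimes\sigma\mapsto w\sigma\otimes f\,w\qquad(f\in\Sym V,\ w\in W),
\end{equation}
which is bijective.
\end{proof}

\section{Fourier--Mukai duality}\label{duality}

\subsection{The equivalence}
Let $\Phi\colon D(\cO_Y)\to D(\cO_X)$ be the integral transform with kernel $\cP$. Mukai \cite{Mu} proved that $\Phi$ is an equivalence. He also showed that it identifies sheaves of finite length on $Y$ with homogeneous, that is, translation invariant, vector bundles on $X$.

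Fix a finite cover of $Y$ by $W$-stable affine open sets $\Omega_i$, and write $\Omega_I$ for their intersections. For a complex $N$ of $\hH$-modules, let $\Psi(N)$ be the complex of $\cH$-modules whose sections over $\Xi$ form the total \v Cech complex with terms
\begin{equation}\label{Cech}
N(\Omega_I)\otimes_{\hH(\Omega_I)}\cK(\Xi\times\Omega_I).
\end{equation}

\begin{theorem}\label{main}
For any $X$, $W$, $c$, and $\hbar\in\{0,1\}$, the functor $\Psi$ induces equivalences
\[
D(\hH)\simeq D(\cH),\qquad D^b(\hH)\simeq D^b(\cH).
\]
On the underlying complexes of $\cO$-modules it coincides with $\Phi$. For $F\in D(\cO_Y)$, we have
\begin{equation}\label{induced}
\Psi(F\otimes_{\cO_Y}\hH)=\Phi(F)\otimes_{\cO_X}\cH .
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{free}, the term \eqref{Cech} equals $N(\Omega_I)\otimes_{\cO(\Omega_I)}\cP(\Xi\times\Omega_I)$ as an $\cO(\Xi)$-module. So the complex of $\cO_X$-modules underlying $\Psi(N)$ is the \v Cech complex computing $\Phi(N)$. In particular, $\Psi$ preserves quasi-isomorphisms and direct sums.

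For $N=F\otimes\hH$, the term \eqref{Cech} is
\[
F(\Omega_I)\otimes_{\cO(\Omega_I)}\cP(\Xi\times\Omega_I)\otimes_{\cO(\Xi)}\cH(\Xi).
\]
This proves \eqref{induced}. Under this identification, $\Phi$ takes the unit map $F\to F\otimes\hH$ to the unit map $\Phi(F)\to\Phi(F)\otimes\cH$, since both are induced by $\sigma\mapsto\sigma\otimes1$.

By (PBW), the induction functors are exact. They are left adjoint to the forgetful functors. Thus, for any $N\in D(\hH)$, we obtain bijections
\begin{align*}
\Hom_{\hH}(F\otimes\hH,N)&=\Hom_{\cO_Y}(F,N)=\Hom_{\cO_X}(\Phi(F),\Phi(N))\\
&=\Hom_{\cH}(\Psi(F\otimes\hH),\Psi(N)).
\end{align*}
By the compatibility of the unit maps, their composite is the map induced by $\Psi$.

The forgetful functors preserve direct sums and detect zero objects. Hence the modules induced from perfect complexes are compact generators of $D(\hH)$ and of $D(\cH)$. The objects $N'$ for which $\Psi$ is bijective on $\Hom(N',N)$ for all $N$ form a triangulated subcategory closed under direct sums. It contains the generators, so $\Psi$ is fully faithful. Its image is closed under cones and direct sums and contains all induced complexes, by \eqref{induced}. So $\Psi$ is an equivalence.

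Finally, an equivalence preserves compact objects. By (PBW), both sheaves of algebras are Noetherian of finite homological dimension. So the compact objects are exactly the bounded complexes with coherent cohomology.
\end{proof}

Together with Mukai's description of homogeneous bundles, this gives the following statement.

\begin{cor}\label{points}
The functor $\Psi$ is an equivalence between finite-dimensional $\hH$-modules and $\cH$-modules that are homogeneous vector bundles on $X$. It takes dimension to rank.
\end{cor}

\subsection{Global sections}
Let $K_0$ denote the component of $Y^s$ through $0$. Let $H_0$ be the classical rational Cherednik algebra of $(V,W)$ with couplings $c^\vee(s,K_0)$. It is generated by $W$, the polynomials in $\lambda$, and the commuting Dunkl operators, which form a copy of $\Sym V$. The subalgebra $(\Sym V)^W$ is central in $H_0$ \cite{EG}. Consider the Verma module
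\[
M=\C\otimes_{\C[\lambda]}H_0\cong\Sym V\rtimes W,\qquad\fG=\End_{H_0}(M).
\]
An endomorphism of $M$ is left multiplication by an element of $\Sym V\rtimes W$. So $\fG$ is a graded subalgebra of $\Sym V\rtimes W$. It contains $\C W$, and its centre contains $(\Sym V)^W$.

\begin{theorem}\label{global}
There is an isomorphism of algebras $\Theta\colon\fG\to\Gamma(X/W,\cH)$. It is the identity on $\C W$, and for every non-zero homogeneous $b\in\fG$ the operator $\Theta(b)$ has principal symbol $b$.
\end{theorem}

\begin{proof}
Let $\C_0$ be the skyscraper sheaf at $0\in Y$. The module $\C_0\otimes\hH$ is supported at $0$. Near this point the operators $p_y$ split \eqref{ext} equivariantly. By (Loc), $\C_0\otimes\hH$ is then identified with $M$, and its endomorphism algebra with $\fG$.

Since $\Phi(\C_0)=\cO_X$, formula \eqref{induced} gives $\Psi(M)=\cH$. Thus $\Psi$ induces an isomorphism $\Theta$ from $\fG$ to $\End_{\cH}(\cH)=\Gamma(X/W,\cH)$. Explicitly, $\Theta(b)$ is the restriction to $X\times\{0\}$ of $\tilde b(\sigma\otimes1)$. Here $\tilde b$ is a local section of $\hH$ of the same order representing $b$, and $\sigma$ is a local section of $\cP$ equal to $1$ on $X\times\{0\}$. The remaining claims follow from \eqref{grmap}.
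\end{proof}

On the centre of $H_0$, the map $\Theta$ is a form of the substitution procedure used in \cite{EFMV,Ch19,Ch24}.

\subsection{Calogero--Moser varieties}
Let $e=|W|^{-1}\sum_ww$. The sheaf $e\hH e\subset\cA_\eta^We$ is commutative, so we can define
\[
Z=\Spec_{Y/W}(e\hH e).
\]
Over the locus in $Y$ where $W$ acts freely, $Z$ coincides with $X^\natural/W$ if $\hbar=1$, and with $T^*Y/W$ if $\hbar=0$.

We recall two results of Etingof and Ginzburg \cite{EG}. If the spectrum of the centre of a classical rational Cherednik algebra is smooth, then each of its simple modules is the regular representation of the group. This spectrum is smooth for symmetric groups with non-zero coupling, and for the groups $(\Z/m)^N\rtimes S_N$ with generic couplings.

\begin{theorem}\label{variety}
Let $E$ be an elliptic curve and $X=E^N$. Suppose that either
\begin{enumerate}
\item $W=S_N$ and $c\neq0$, or
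\item $W=(\Z/m)^N\rtimes S_N$, where $\Z/m$ acts on $E$ by automorphisms, $m\in\{2,3,4,6\}$, and $c$ is generic.
\end{enumerate}
Then $Z$ is a smooth variety of dimension $2N$, and
\[
D^b(\cH)\simeq D^b(\mathrm{Coh}\,Z).
\]
The points of $Z$ correspond to $\cH$-modules that are vector bundles of rank $|W|$.
\end{theorem}

\begin{proof}
The stabiliser of a point of $Y\cong E^N$ is a product of symmetric groups and wreath products. In case (1), the coupling $c^\vee$ is non-zero. In case (2), it is generic, since \eqref{dualc} is bijective, and so the couplings of each factor of each stabiliser are generic.

The subalgebra $\cO(\Omega)^W$ is central in $\hH(\Omega)$, so a simple $\hH(\Omega)$-module is supported on one orbit. By (Loc) and the results just recalled, it is the regular representation of $W$. Hence $e$ kills no simple module, that is, $\hH e\hH=\hH$. So $\hH$ is Morita equivalent to $e\hH e$. The latter has finite homological dimension, so $Z$ is smooth. It remains to apply Theorem~\ref{main} and Corollary~\ref{points}.
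\end{proof}

For $N=1$ and $m=2$, this is a statement of the same kind as Arinkin's theorem \cite{Ar}.

\subsection{The classical case}
Let $\hbar=0$, so that $\cH$ and $\hH$ are the classical Cherednik algebras of $(X,c)$ and $(Y,c^\vee)$. Let $B$ and $\widehat B$ be the algebras of global sections of their centres. These are the algebras of Hamiltonians of the two classical systems.

\begin{prop}\label{classical}
There is a symbol-preserving isomorphism $B\cong\widehat B$ with respect to which $\Psi$ is linear. Both algebras have associated graded algebra $(\Sym V)^W$.
\end{prop}

\begin{proof}
Right multiplication by $z\in B$ on $\cK$ is an element of $\mathcal G$. By Lemma~\ref{commute}, it equals $D(a)$ for some $a\in\cA_\eta$ with the same symbol as $z$. This element preserves $\cK$ and commutes with the action of $\hH$. By \eqref{free}, it is a central global section of $\hH$. We obtain an embedding $B\to\widehat B$ for which $\Psi$ is linear.

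Clearly $\gr\widehat B\subset(\Sym V)^W$. Multiplication by $e$ is a filtered isomorphism from the centre of $\cH$ onto $e\cH e$; this is the Satake isomorphism of \cite{EG}, applied locally. By Theorem~\ref{global}, $\gr B\cong e\fG e=(\Sym V)^We$. So the embedding is surjective.
\end{proof}

\section{Integrals of elliptic spin Calogero--Moser systems}\label{spin}

\subsection{The algebra of all integrals}
Let $\hbar=1$, and let $W$ be a Weyl group acting on $V$ as a real reflection group. We take the coordinates $x_i$ and the roots $\alpha_s$ to be real, and identify $V$ with $V^*$ by the standard bilinear form. Let $\wp_s$ be the Weierstrass function of $E_s$, and put
\[
L=\Delta-\sum_{(s,T)}(\alpha_s,\alpha_s)\,c(s,T)\,\wp_s(\alpha_s(x)-z_T)\,\big(c(s,T)+s\big).
\]
This element commutes with $W$. Near any point, it differs from the sum of squares of the local Dunkl operators by a regular element of order zero. By (Loc), $L\in\Gamma(X/W,\cH)$.

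Let $U$ be a right $W$-module, and let $P_s$ denote the action of $s$ on it. Replacing $s$ by $P_s$ in $L$ gives the spin Calogero--Moser operator $L_U$. We denote by $\cI_U$ the algebra of \emph{all} differential operators on $X$ with rational $\End U$-valued coefficients that commute with $L_U$ and with the diagonal action of $W$.

Define the Gaudin Hamiltonians
\[
G_\eta(\xi)=\sum_sg_s\frac{(\alpha_s,\eta)}{(\alpha_s,\xi)}P_s,\qquad
g_s=\frac{(\alpha_s,\alpha_s)}{A_s}\sum_{T\subset X^s}c(s,T).
\]
Let $\fG_U$ be the graded algebra of $W$-equivariant polynomial maps $a\colon V\to\End U$ such that $[a(\xi),G_\eta(\xi)]=0$ for all $\eta\in V$.

For $X=Q^\vee\otimes E$, where $Q^\vee$ is the coroot lattice, and $c(s_\alpha,T)=c_\alpha$, the operator $L_U$ is \eqref{standard}. In this case $g_{s_\alpha}=c_\alpha(\alpha,\alpha)/\mathrm{area}(E)$. Other choices give the twisted systems and the five-parameter $BC_N$ system of Inozemtsev.

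\begin{theorem}\label{integrals}
Let $U$ be irreducible, and let the couplings be arbitrary. There is an isomorphism of algebras $\fG_U\to\cI_U$ sending each non-zero homogeneous $a\in\fG_U$ to an integral with principal symbol $a(\xi)$.
\end{theorem}

We first show that every integral comes from the Cherednik algebra. The argument follows \cite[Proposition 3.1]{CEO}.

\begin{lemma}\label{regular}
If $a\in\cD_{\rm rat}\rtimes W$ and $[L,a]\in\cH(\Xi)$, then $a\in\cH(\Xi)$.
\end{lemma}

\begin{proof}
Let $a$ have order $m$ and symbol $a_m(x,\xi)$. The symbol of $[L,a]$ in order $m+1$ is $2\sum_i\xi_i\partial_{x_i}a_m$, and it is regular on $\Xi$. If $a_m$ had a pole of order $k>0$ along a divisor, this expression would have a pole of order $k+1$ there. So $a_m$ is regular. By (PBW), we can subtract from $a$ an element of $\cH(\Xi)$ with the same symbol, and conclude by induction on $m$.
\end{proof}

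\begin{proof}[Proof of Theorem \ref{integrals}]
Write $U=e_U\C W$ for a primitive idempotent $e_U$. Left multiplication on $e_U(\cD_{\rm rat}\rtimes W)=U\otimes\cD_{\rm rat}$ gives an isomorphism
\[
e_U(\cD_{\rm rat}\rtimes W)e_U\cong(\End U\otimes\cD_{\rm rat})^W,
\]
which takes $e_UL$ to $L_U$. By Lemma~\ref{regular}, $\cI_U$ is contained in
\[
e_U\Gamma(X/W,\cH)e_U=\Theta(e_U\fG e_U).
\]

To prove the opposite inclusion, let $\widetilde L=\Theta(\sum_i\xi_i^2)$. It is central in $\Gamma(X/W,\cH)$, and $L-\widetilde L$ has order at most one. Consider the involution $\iota(x,\lambda)=(-x,-\lambda)$. It preserves every hypertorus $T$, because $2x=x+sx\in X^s_0$ for $x\in X^s$. So it acts on $\cH$, and by \eqref{Poincare} and \eqref{dualc} it acts compatibly on $\cP$, $\hH$ and $\cK$. Therefore $\Theta$ commutes with $\iota$, and both $L$ and $\widetilde L$ are $\iota$-invariant. The first order symbol of $L-\widetilde L$ lies in $V\otimes\C W$, on which $\iota$ acts by $-1$, so it vanishes. Thus $L-\widetilde L$ lies in $\Gamma(X/W,F_0\cH)=\C W$ and commutes with $W$. It follows that $e_UL-e_U\widetilde L$ is a scalar multiple of $e_U$. Hence
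\[
\cI_U=\Theta(e_U\fG e_U).
\]

It remains to identify $e_U\fG e_U=\End_{H_0}(M(U))$, where $M(U)=e_UM=U\otimes\C[\xi]$. The endomorphisms of $M(U)$ that commute with $\C[\xi]\rtimes W$ are the equivariant polynomial maps $a\colon V\to\End U$. By \eqref{dualc}, $c^\vee(s,K_0)=-\pi g_s/2$. So the commutation relations of $H_0$ show that the linear function $(\eta,\lambda)$ acts on $M(U)$ by
\[
u\otimes f\mapsto\frac\pi2\sum_sg_s\frac{(\alpha_s,\eta)}{(\alpha_s,\xi)}\,\big(us\otimes f-us\otimes sf\big).
\]
The first terms add up to $\frac\pi2G_\eta(\xi)$. The second terms are given by the right action of $\C(\xi)\rtimes W$, so they commute with $a$. Thus $a$ commutes with $H_0$ if and only if $a\in\fG_U$.
\end{proof}

\begin{remark}
The algebra $\cI_U$ does not depend on the modulus of the elliptic curve for the operator \eqref{standard}. It is a finite module over the central subalgebra $\C[\xi]^W$. For real couplings the operators $G_\eta(\xi)$ are simultaneously diagonalisable at generic $\xi$. The rank of $\cI_U$ over $\C[\xi]^W$ is then the sum of the squares of the dimensions of their joint eigenspaces.
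\end{remark}

\subsection{Classical root systems}
We use the following results on Verma modules. Suppose that the spectrum of the centre of $H_0$ is smooth and that $U$ is irreducible. Then $\End_{H_0}(M(U))$ is a graded polynomial algebra in $n$ variables, and $(U\otimes\C[\xi])^W$ is a free graded module of rank one over it \cite{Be}. Moreover, non-isomorphic irreducible representations lie in different blocks \cite{Go}, so there are no non-zero maps between their Verma modules.

\subsubsection{$A$-series}
Let $X=E^N$ and $W=S_N$, so that
\[
L_U=\Delta-2\sum_{i<j}c\,(c+P_{ij})\,\wp(x_i-x_j).
\]

\begin{cor}\label{hooks}
Let $c\neq0$, and let $U_\mu$ be the irreducible representation with Young diagram $\mu$. Then $\cI_{U_\mu}$ is a commutative polynomial algebra in $N$ generators, whose orders are the hook lengths of $\mu$. For $U=(\C^r)^{\otimes N}$, we have
\[
\cI_U=\bigoplus_\mu\End(V_\mu)\otimes\cI_{U_\mu},
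\]
where $\mu$ has at most $r$ rows and $V_\mu$ is the corresponding irreducible $gl_r$-module.
\end{cor}

\begin{proof}
Up to a power of $q$, the Hilbert series of $(U_\mu\otimes\C[\xi])^{S_N}$ is $\prod_h(1-q^h)^{-1}$, where $h$ runs over the hook lengths. This determines the degrees of the generators of $\fG_{U_\mu}$, and the first claim follows from Theorem~\ref{integrals}.

By Schur--Weyl duality, $U=\bigoplus_\mu V_\mu\otimes U_\mu$. By Lemma~\ref{regular} and Theorem~\ref{global}, a block of an integral between $U_\mu$ and $U_\nu$ gives a map between the corresponding Verma modules. So it vanishes for $\mu\neq\nu$.
\end{proof}

For a one-row diagram we recover the scalar integrals of orders $1,\dots,N$. The same graded polynomial algebras occur as Bethe algebras of the rational Gaudin model in the work of Mukhin, Tarasov, and Varchenko \cite{MTV}.

\begin{example}
Let $N=3$ and $\mu=(2,1)$, with hook lengths $3,1,1$. Besides the momentum $p=\partial_1+\partial_2+\partial_3$, there must be another integral of order one. It is (cf.\ \cite{DI})
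\[
I=P_{23}\partial_1+P_{13}\partial_2+P_{12}\partial_3-c\,f\,[P_{23},P_{13}],
\]
where $f=\zeta(x_1-x_2)+\zeta(x_2-x_3)+\zeta(x_3-x_1)$. Using $P_{12}+P_{13}+P_{23}=0$ and $f^2=\sum_{i<j}\wp(x_i-x_j)$, one finds
\[
L_U=\tfrac23I^2+\tfrac13p^2 .
\]
The algebra of all integrals is freely generated by $p$, $I$, and an integral with scalar symbol $\xi_1^3+\xi_2^3+\xi_3^3$.
\end{example}

\subsubsection{$B$-series}
Let $X=E^N$, and let $W$ be the Weyl group of type $B_N$. Then $L_U$ is the spin Inozemtsev operator with five couplings. Its algebra of integrals depends only on the two numbers $g_s$. Irreducible representations are labelled by pairs of Young diagrams with $N$ boxes in total. Up to a power of $q$, the Hilbert series of $(U\otimes\C[\xi])^W$ is $\prod_h(1-q^{2h})^{-1}$, where $h$ runs over the hook lengths of both diagrams. So for generic couplings $\cI_U$ is a polynomial algebra, with generators of orders $2h$.

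\subsection{Generalised systems}
Let $L_U$ be the operator \eqref{standard}, with $U$ irreducible. Let $R_0\subset R$ be a parabolic subsystem with Weyl group $W_0$ and fixed subspace $\Pi\subset V$. Assume the invariance condition of \cite{F,FVV},
\begin{equation}\label{inv}
\sum_{\alpha\in R_0}c_\alpha\frac{(\alpha,u)(\alpha,v)}{(\alpha,\alpha)}=(u,v)\qquad\text{for all }u,v\in\Pi^\perp .
\end{equation}
Consider the operator on $U^{W_0}$-valued functions on $\Pi$ given by
\[
L_\Pi=\Delta_\Pi-\sum_{\alpha\in R_+\setminus R_0}(\alpha,\alpha)\,c_\alpha(c_\alpha+P_\alpha)\,\wp((\alpha,x)).
\]
It is the elliptic version of the operator in \cite[Theorem 3.3]{FVV}.

\begin{cor}\label{restricted}
There is a homomorphism from $\cI_U\cong\fG_U$ to the algebra of differential operators commuting with $L_\Pi$ near a generic point of $\Pi$. It sends $L_U$ to $L_\Pi$. A homogeneous $a\in\fG_U$ goes to an operator whose symbol in order $\deg a$ is the restriction of $a(\xi)$ to $\xi\in\Pi$ and to $U^{W_0}$.
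\end{cor}

\begin{proof}
A generic point $x\in\Pi$ has stabiliser $W_0$. Formal conjugation by $\prod_{\alpha\in R_0\cap R_+}(\alpha,\cdot)^{c_\alpha}$ identifies the local Dunkl operators at $x$ with the usual ones for $W_0$. By \eqref{inv} and \cite[Lemma 3.1]{FVV}, the space $\mathcal C$ of germs at $x$ of analytic functions on $\Pi$ is a left $\cH_x$-module. Functions act on it through their restrictions, and $W_0$ acts trivially. The Dunkl operators along $\Pi$ act as derivatives, and those orthogonal to $\Pi$ act by zero.

By (Loc), $\cI_U=e_U\Gamma(X/W,\cH)e_U$ acts on
\[
e_U(\C W\otimes_{W_0}\mathcal C)=U^{W_0}\otimes\mathcal C
\]
by differential operators with the stated symbols. The sum of squares of the local Dunkl operators acts as $\Delta_\Pi$. The remaining terms of $L$ with $\alpha\in R_0$ act by zero, since $\wp(z)-z^{-2}$ vanishes at $z=0$. The terms with $\alpha\notin R_0$ give the potential of $L_\Pi$.
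\end{proof}

In particular, $\C[\xi]^W$ provides $\dim\Pi$ algebraically independent commuting integrals of $L_\Pi$ with scalar symbols. In type $A$, the image of the whole algebra of Corollary~\ref{hooks} is commutative. It is an elliptic counterpart of the extra integrals of \cite[Section 5]{FVV}.

\begin{thebibliography}{99}
\footnotesize

\bibitem{ACL}
P.\,C.\ Argyres, O.\ Chalykh, and Y.\ L\"u, \textit{Complex crystallographic reflection groups and Seiberg--Witten integrable systems: rank 1 case}, arXiv:2309.12760.

\bibitem{Ar}
D.\ Arinkin, \textit{Orthogonality of natural sheaves on moduli stacks of $SL(2)$-bundles with connections on $\mathbb P^1$ minus 4 points}, Selecta Math.\ (N.S.) 7 (2001), 213--239.

\bibitem{Be}
G.\ Bellamy, \textit{Endomorphisms of Verma modules for rational Cherednik algebras}, Transform.\ Groups 19 (2014), 699--720.

\bibitem{BGHP}
D.\ Bernard, M.\ Gaudin, F.\,D.\,M.\ Haldane, and V.\ Pasquier, \textit{Yang--Baxter equation in spin chains with long range interactions}, J.\ Phys.\ A 26 (1993), 5219--5236.

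\bibitem{BE}
R.\ Bezrukavnikov and P.\ Etingof, \textit{Parabolic induction and restriction functors for rational Cherednik algebras}, Selecta Math.\ (N.S.) 14 (2009), 397--425.

\bibitem{BFV}
V.\,M.\ Buchstaber, G.\ Felder, and A.\,P.\ Veselov, \textit{Elliptic Dunkl operators, root systems, and functional equations}, Duke Math.\ J.\ 76 (1994), 885--911.

\bibitem{Ch19}
O.\ Chalykh, \textit{Quantum Lax pairs via Dunkl and Cherednik operators}, Comm.\ Math.\ Phys.\ 369 (2019), 261--316.

\bibitem{Ch24}
O.\ Chalykh, \textit{Integrability of the Inozemtsev spin chain}, arXiv:2407.03276.

\bibitem{CEO}
O.\ Chalykh, P.\ Etingof, and A.\ Oblomkov, \textit{Generalized Lam\'e operators}, Comm.\ Math.\ Phys.\ 239 (2003), 115--153.

\bibitem{Ch94}
I.\ Cherednik, \textit{Integration of quantum many-body problems by affine Knizhnik--Zamolodchikov equations}, Adv.\ Math.\ 106 (1994), 65--95.

\bibitem{Ch95}
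I.\ Cherednik, \textit{Elliptic quantum many-body problem and double affine Knizhnik--Zamolodchikov equation}, Comm.\ Math.\ Phys.\ 169 (1995), 441--461.

\bibitem{DI}
J.\ Dittrich and V.\,I.\ Inozemtsev, \textit{Towards the proof of complete integrability of quantum elliptic many-body systems with spin degrees of freedom}, Regul.\ Chaotic Dyn.\ 14 (2009), 218--222.

\bibitem{Et}
P.\ Etingof, \textit{Cherednik and Hecke algebras of varieties with a finite group action}, Mosc.\ Math.\ J.\ 17 (2017), 635--666.

\bibitem{EFMV}
P.\ Etingof, G.\ Felder, X.\ Ma, and A.\ Veselov, \textit{On elliptic Calogero--Moser systems for complex crystallographic reflection groups}, J.\ Algebra 329 (2011), 107--129.

\bibitem{EG}
P.\ Etingof and V.\ Ginzburg, \textit{Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent.\ Math.\ 147 (2002), 243--348.

\bibitem{EM}
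P.\ Etingof and X.\ Ma, \textit{On elliptic Dunkl operators}, Michigan Math.\ J.\ 57 (2008), 293--304.

\bibitem{F}
M.\ Feigin, \textit{Generalized Calogero--Moser systems from rational Cherednik algebras}, Selecta Math.\ (N.S.) 18 (2012), 253--281.

\bibitem{FVV}
M.\ Feigin, M.\ Vasilev, and M.\ Vrabec, \textit{Generalised spin Calogero--Moser systems from Cherednik algebras}, arXiv:2509.14099.

\bibitem{Go}
I.\ Gordon, \textit{Baby Verma modules for rational Cherednik algebras}, Bull.\ London Math.\ Soc.\ 35 (2003), 321--336.

\bibitem{Gr}
M.\ Groechenig, \textit{Hilbert schemes as moduli of Higgs bundles and local systems}, Int.\ Math.\ Res.\ Not.\ (2014), 6523--6575.

\bibitem{HH}
Z.\ Ha and F.\,D.\,M.\ Haldane, \textit{Models with inverse-square exchange}, Phys.\ Rev.\ B 46 (1992), 9359--9368.

\bibitem{La}
G.\ Laumon, \textit{Transformation de Fourier g\'en\'eralis\'ee}, arXiv:alg-geom/9603004.

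\bibitem{MP}
J.\,A.\ Minahan and A.\,P.\ Polychronakos, \textit{Integrable systems for particles with internal degrees of freedom}, Phys.\ Lett.\ B 302 (1993), 265--270.

\bibitem{Mu}
S.\ Mukai, \textit{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math.\ J.\ 81 (1981), 153--175.

\bibitem{MTV}
E.\ Mukhin, V.\ Tarasov, and A.\ Varchenko, \textit{Schubert calculus and representations of the general linear group}, J.\ Amer.\ Math.\ Soc.\ 22 (2009), 909--940.

\bibitem{Ne}
T.\ Nevins, \textit{Mirabolic Langlands duality and the quantum Calogero--Moser system}, Transform.\ Groups 14 (2009), 931--983.

\bibitem{PR}
A.\ Polishchuk and M.\ Rothstein, \textit{Fourier transform for $D$-algebras, I}, Duke Math.\ J.\ 109 (2001), 123--146.

\bibitem{Ro}
M.\ Rothstein, \textit{Sheaves with connection on abelian varieties}, Duke Math.\ J.\ 84 (1996), 565--598.

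\end{thebibliography}
\end{document}
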